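\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{alphThm}{Theorem}
\renewcommand{\thealphThm}{\Alph{alphThm}}
\newtheorem{alphCor}[alphThm]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{recollect}[thm]{Recollections}
\newtheorem{setting}[thm]{Setting}

\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Rig}{\mathrm{Rig}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\op}{^{\mathrm{op}}}
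\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bSym}{\mathbf{Sym}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\title[Norms and the inverse problem for K-theory]{Multiplicative norms and the inverse problem for the algebraic K-theory of tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
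We determine all the structure that a tensor product on a stable category induces on its nonconnective algebraic K-theory. Inverting the K-theory equivalences between stably symmetric monoidal categories yields the algebras over a monad on spectra, which is assembled from Hill--Hopkins--Ravenel norms and the K-theory of the group algebras of the symmetric groups. There are versions for localizing motives and for every one-coloured operad. For rigid categories whose unit has endomorphism ring $k$, exactly two further pieces of structure appear: an involution and a dimension map to $k^{BS^1}$. This answers a question of Ramzi and gives a rigid version of the theorem of Ramzi--Sosnilo--Winges that every motive comes from a stable category.

We give three applications: (1) a formula for all natural operations on the K-groups of tensor categories, in positive and negative degrees; (2) every linear $\EE_3$-monoidal category is equivalent, as far as homotopy K-theory can see, to a symmetric monoidal one; and (3) every animated $\lambda$-ring is the K-theory spectrum of a tensor category.
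\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of the power of algebraic K-theory comes from the structure that it inherits from a tensor product. On $K_0$ there are Grothendieck's $\lambda$-operations. Beyond $K_0$ there are an $\EE_\infty$-ring structure \cite{BGT14}, functoriality in polynomial functors \cite{BGMN} and, by recent work of Hilman--Ramzi \cite{HR}, multiplicative norms in the sense of \cite{HHR}. Each of these results adds to the list of structures that K-theory is known to carry. None of them says whether the list is complete.

Asking for a complete list is an inverse problem: which spectra, with which additional data, are the K-theory of a tensor category? Without a tensor product every spectrum occurs, by Ramzi--Sosnilo--Winges \cite{RSW24,RSW}. The multiplicative problem is one of the motivations given in \cite{HR} for studying tensor powers of motives, and for rigid categories it is \cite[Question 2.20]{Noshift}. We solve it here in the form of an equivalence of homotopy theories. In short, operations built from the norms for the symmetric groups account for everything, and rigidity adds an involution and a dimension.

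\subsection{The main results}
Throughout, ``category'' means $\infty$-category and $k$ is a commutative ring spectrum. We write $\Cat_k$ for the small idempotent-complete $k$-linear stable categories, and $U\colon\Cat_k\to\Mot_k$ for the universal finitary localizing invariant. A \emph{tensor category} is an object of $\CAlg(\Cat_k)$. We call a functor a \emph{Dwyer--Kan localization} if it exhibits its target as the localization of its source at the maps it inverts. Such a functor is in particular essentially surjective.

The main theorem of \cite{RSW} says that $U$ is a Dwyer--Kan localization. Our first result extends this to categories with multiplicative structure. Let $\cO$ be a one-coloured $\infty$-operad.

\begin{alphThm}[cf.\ Theorem \ref{thm:operad}]\label{A}
The free $\cO$-algebra monad on $\Cat_k$ descends to a monad $\bT_\cO$ on $\Mot_k$ which preserves sifted colimits. The functor $U$ lifts to a Dwyer--Kan localization
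\[\Alg_\cO(\Cat_k)\longrightarrow\Alg_{\bT_\cO}(\Mot_k).\]
\end{alphThm}

A $\bT_\cO$-algebra has more structure than an $\cO$-algebra in motives, because $U$ does not commute with homotopy orbits. On K-theory, the difference is measured by norms. For a spectrum $X$, let $\mathrm N^nX$ be the genuine $\Sigma_n$-spectrum $X^{\otimes n}$, that is, the norm from $\Sigma_{n-1}$ to $\Sigma_n$ of $X$ with its trivial action. We put $\mathrm N^0X=\Sph$.

\begin{alphThm}[cf.\ Theorem \ref{thm:spectra}]\label{B}
Nonconnective K-theory lifts to a Dwyer--Kan localization
\[K\colon\Alg_\cO(\Cat_k)\longrightarrow\Alg_{\TT_\cO}(\Sp)\]
for a monad $\TT_\cO$ on spectra with underlying functor
\[\TT_\cO(X)\simeq\bigoplus_{n\geq0}\big(\bK_{\cO,n}\otimes\mathrm N^nX\big)^{\Sigma_n}.\]
Here $\bK_{\cO,n}$ is a genuine $\Sigma_n$-spectrum with $H$-fixed points $K(\cO(n)_{hH}\otimes\Perf(k))$. For $\cO=\EE_\infty$ these fixed points are $K(k[H])$.
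\end{alphThm}

We write $\Lambda_k=\Alg_{\TT_{\EE_\infty}}(\Sp)$ and call its objects \emph{$\lambda$-ring spectra over $k$}. When $k$ is a field of characteristic zero, the discrete ones are Grothendieck's $\lambda$-rings. By Theorem \ref{B}, a commutative ring spectrum is the K-theory of a $k$-linear tensor category if and only if it underlies a $\lambda$-ring spectrum over $k$.

Most tensor categories in practice are \emph{rigid}, meaning that all their objects are dualizable. Rigidity is not described by an operad, and this case needs a separate argument. Let $\Rig_k\subseteq\CAlg(\Cat_k)$ be the full subcategory of rigid $R$ for which $k\to\End(\one_R)$ is an equivalence. Every rigid stable category lies in $\Rig_k$ for $k=\End(\one)$. Passage to opposite categories induces a $C_2$-action on $\Lambda_k$, and we call the objects of $\Lambda_k^{hC_2}$ \emph{$\lambda$-ring spectra with involution}.

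\begin{alphThm}[cf.\ Theorems \ref{thm:rigidmonadic} and \ref{thm:rigid}]\label{C}
The spectrum $k^{BS^1}$ is canonically a $\lambda$-ring spectrum with involution. K-theory, together with dualization and the dimension map, defines a Dwyer--Kan localization
\[K\colon\Rig_k\longrightarrow\big(\Lambda_k^{hC_2}\big)_{/k^{BS^1}}.\]
The analogous statement holds for motives.
\end{alphThm}

Thus the K-theory rings of rigid categories are exactly the rings which underlie, for some $k$, a $\lambda$-ring spectrum with an involution and a map to $k^{BS^1}$. This turns the inverse problem into a problem about structured ring spectra. For a particular ring that problem can still be hard, and we make no claim about, say, $\mathrm{MU}$.

The proofs build categories by attaching cells along fully faithful functors. The difficulty is that $U$ preserves very few colimits, and in particular not the geometric realizations from which pushouts of algebras are formed. We therefore filter each cell attachment by \emph{full} subcategories with computable quotients. For operads this comes from a class of filtered categories which is closed under tensor products and suitable colimits (Proposition \ref{prop:strict}). For rigid categories it comes from a derived form of Weyl's traceless tensors (Proposition \ref{prop:traceless}).

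\subsection{Applications}
The functors $K_a$ become corepresentable after localization, so we can list their natural operations. Let $\rho_n$ be the permutation representation of $\Sigma_n$ on $\mathbb R^n$.

\begin{alphCor}[cf.\ Corollary \ref{cor:operations}]
For all integers $a,b$, the natural operations $K_a\to K_b$ on $k$-linear tensor categories form the group $\bigoplus_{n\geq0}\pi_b^{\Sigma_n}(\bK_{\EE_\infty,n}\otimes S^{a\rho_n})$.
\end{alphCor}

An ordinary $\EE_3$-monoidal category is automatically symmetric, but a stable one is not. After inverting the equivalences on homotopy K-theory $KH$, the distinction disappears again.

\begin{alphThm}[cf.\ Theorem \ref{thm:E3}]
Let $k$ be a discrete commutative ring and $m\geq3$. The forgetful functor $\CAlg(\Cat_k)\to\Alg_{\EE_m}(\Cat_k)$ induces an equivalence between the localizations at the $KH$-equivalences.
\end{alphThm}

Finally, we realize a large class of algebraic objects as entire K-theory spectra.

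\begin{alphThm}[cf.\ Theorem \ref{thm:lambda}]
Let $k$ be a field of characteristic zero. Every animated $\lambda$-ring $L$ is the K-theory spectrum of a $k$-linear tensor category. If $\pi_0L$ has a $\lambda$-homomorphism to the binomial ring $k$, the category can be chosen in $\Rig_k$.
\end{alphThm}

\subsection{Relation to other work}
The model for such statements is Thomason's theorem that symmetric monoidal categories present connective spectra \cite{Tho}. Theorem \ref{A} for the trivial operad is the theorem of \cite{RSW}, which we use as an input. That tensor powers preserve motivic equivalences is, for $k=\Sph$, due to Hilman--Ramzi \cite[Prop.\ 4.1.4]{HR}. Our Proposition \ref{prop:powers} adapts their isotropy separation argument, and the formula in Theorem \ref{B} uses their norms.

The closest predecessor of Theorem \ref{C} is \cite{Noshift}. There Ramzi combines \cite{RSW} with a description of free rigid categories, due to Barkan--Steinebrunner and to himself \cite{Free}, in order to create and kill individual K-theory classes. He obtains rigid categories with K-theory $k^{BS^1}$ and, extending work of Levy \cite{Levy}, realizes every commutative ring as a $K_0$. He describes these results as approximations to a rigid version of \cite{RSW}. Theorem \ref{C} is such a version, and a rigid category with K-theory $k^{BS^1}$ appears in it as the terminal object. The idea of controlling rigid extensions through dimensions is his. For a single generator in characteristic zero, Proposition \ref{prop:traceless} reflects the known structure of Deligne's category $\mathrm{Rep}(GL_t)$, see \cite{CW}.

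Filtrations of free extensions of algebras are a standard tool, see \cite{SS,EM}. Lemma \ref{lem:approx} is a form of Cisinski's approximation theorem \cite[\S7.6]{Cis}.

\subsection{Organization of the paper}
In \S\ref{sec:elements} we prove a criterion for lifting algebraic structure through a localization, and we introduce strict filtrations. Theorems \ref{A} and \ref{B} are proved in \S\ref{sec:operads}, and Theorem \ref{C} in \S\ref{sec:rigid}. The applications occupy \S\ref{sec:applications}. Appendix \ref{app} derives the formula for mapping spectra in free rigid categories in the form that we use.

\section{Elements}\label{sec:elements}

\subsection{Preliminaries}

\begin{recollect}[Linear categories]\label{rec:linear}
The category $\Cat_k=\Mod_{\Perf(k)}(\Cat^{\mathrm{perf}})$ is semiadditive, compactly generated and presentably symmetric monoidal. We write $\hom$ for mapping $k$-modules, and use the following standard facts.
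\begin{enumerate}
\item For $f\colon A\to B$, the right adjoint $f^R$ of $\Ind(f)$ is $k$-linear and preserves colimits. The Ind-completion of a colimit in $\Cat_k$ is the limit of the Ind-completions along these right adjoints.
\item We have $\hom_{A\otimes B}(a\otimes b,a'\otimes b')\simeq\hom(a,a')\otimes_k\hom(b,b')$. If a finite group $G$ acts on $A$, then $\hom_{A_{hG}}(x,y)\simeq\bigoplus_{g\in G}\hom_A(x,gy)$.
\item A \emph{Karoubi sequence} is a cofiber sequence $A\to B\to B/A$ whose first map is fully faithful. If $y\to\bar y$ is a map in $\Ind(B)$ with $y\in B$, with fiber in $\Ind(A)$ and with $\bar y$ right orthogonal to $A$, then $\hom_{B/A}(x,y)\simeq\hom(x,\bar y)$.
\item If $R$ is a rigid tensor category, then relative tensor products over $R$ preserve Karoubi sequences of $R$-modules. Indeed the relevant right adjoints are $R$-linear \cite[Ch.\ 1, \S9]{GR}.
\end{enumerate}
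\end{recollect}

\begin{recollect}[Motives]\label{rec:motives}
A \emph{finitary localizing invariant} is a functor to a cocomplete stable category which preserves filtered colimits and sends Karoubi sequences to cofiber sequences. The universal one, $U\colon\Cat_k\to\Mot_k$, is symmetric monoidal. The unit $\one\in\Mot_k$ is compact and corepresents $K$ \cite{BGT13,HSS}. The maps inverted by $U$ are the \emph{motivic equivalences}.

We use three results from \cite[Thm.\ 1.5, Prop.\ 2.8, App.\ B]{RSW}. Pushouts of fully faithful functors in $\Cat_k$ are fully faithful, so $U$ preserves such pushouts. Every map factors functorially as a fully faithful functor followed by a motivic equivalence. The functor $U$ is a Dwyer--Kan localization.
\end{recollect}

\begin{recollect}[Monads]\label{rec:monads}
We need two facts from \cite[Lem.\ 4.7.3.13, Cor.\ 4.7.3.16]{HA}.
\begin{enumerate}
\item Let $L\colon\mathcal S\rightleftarrows\cB\colon\Gamma$ be an adjunction of presentable categories such that $\Gamma$ preserves geometric realizations. Then $\cB\to\Alg_{\Gamma L}(\mathcal S)$ has a fully faithful left adjoint. In particular it is a Dwyer--Kan localization.
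\item A functor between two categories monadic over $\mathcal S$, commuting with the forgetful functors, is an equivalence if the comparison maps between free objects are equivalences.
\end{enumerate}
\end{recollect}

\subsection{Lifting algebras through a localization}

\begin{defn}
Let $\cM$ be presentable, let $U\colon\cC\to\cM$ be a functor, and let $\cC$ be equipped with a wide subcategory of \emph{cofibrations}. Call the maps inverted by $U$ \emph{weak equivalences}. We say that $U$ is a \emph{presentation} of $\cM$ if the following hold.
\begin{enumerate}[label=(P\arabic*)]
\item There is an initial object in $\cC$, and all maps out of it are cofibrations. Pushouts of cofibrations exist and are cofibrations. The functor $U$ preserves the initial object and these pushouts.
\item Every map factors functorially as a cofibration followed by a weak equivalence.
\item Every map $UA\to M$ in $\cM$ is equivalent, under $UA$, to the image of a cofibration $A\to B$.
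\end{enumerate}
The presentation is \emph{finitary} if $\cC$ has filtered colimits and $U$ preserves them.
\end{defn}

\begin{lem}\label{lem:approx}
Assume \textup{(P1)} and \textup{(P2)}. Then \textup{(P3)} holds if and only if $U$ is a Dwyer--Kan localization.
\end{lem}
\begin{proof}
The assumptions make $\cC$ a category of cofibrant objects. Let $\gamma\colon\cC\to\mathcal L$ be its localization, formed in a larger universe. By \cite[\S7.2, Prop.\ 7.5.6]{Cis} (see also \cite[\S2]{RSW}), $\mathcal L$ has finite colimits, $\gamma$ preserves the initial object and pushouts along cofibrations, and every map out of $\gamma A$ is represented by a zigzag $A\to B\xleftarrow{\sim}B'$. By (P2), such a map is equivalent under $\gamma A$ to the image of a cofibration. This proves (P3) when $U$ is a localization. It also shows that the induced functor $\bar U\colon\mathcal L\to\cM$ is conservative and preserves finite colimits.

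Now assume (P3). Taking $A$ initial shows that $\bar U$ is essentially surjective. For full faithfulness, it suffices to show that $\Map(X,Y)\to\Map(\bar UX,\bar UY)$ has the lifting property against $S^{n-1}\to\ast$ for all $n\geq0$. A lifting problem consists of a map $S^{n-1}\otimes X\to Y$ and a retraction $r\colon\bar UY'\to\bar UY$, where $Y'=Y\sqcup_{S^{n-1}\otimes X}X$. By (P3), $r$ is equivalent under $\bar UY'$ to the image of a map $Y'\to Y''$. The composite $Y\to Y''$ is an equivalence because $\bar U$ is conservative. Hence $r$ lifts to a retraction $Y'\to Y$, which solves the lifting problem.
\end{proof}

In particular $U\colon\Cat_k\to\Mot_k$ is a finitary presentation, with the fully faithful functors as cofibrations.

\begin{setting}\label{set}
Let $U\colon\cC\to\cM$ be a finitary presentation. Let $F\colon\cC\rightleftarrows\cA\colon V$ be an adjunction with monad $T=VF$, and assume the following.
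\begin{enumerate}[label=(R\arabic*)]
\item The category $\cA$ has filtered colimits, and $V$ preserves them. For every cofibration $A\to B$ and every map $FA\to R$, the pushout $R[A\to B]:=R\sqcup_{FA}FB$ exists.
\item The functor $T$ preserves weak equivalences, and the induced functor $\bT\colon\cM\to\cM$ preserves sifted colimits.
\end{enumerate}
Localization commutes with finite products of categories. So the monoidal category of endofunctors of $\cC$ which preserve weak equivalences acts on $\cM$, compatibly with $U$. Thus $\bT$ is a monad, and we obtain a functor
\[\bU\colon\cA\longrightarrow\Alg_T(\cC)\longrightarrow\Alg_\bT(\cM).\]
It lifts $UV$ and sends $FA$ to the free algebra on $UA$. By (R2) its target is presentable, with sifted colimits computed in $\cM$. Hence $\bU$ preserves filtered colimits.

We call $R\to R[A\to B]$ a \emph{cell attachment}, and say that it is \emph{admissible} if $\bU$ preserves the defining pushout. The \emph{cofibrations} of $\cA$ are the smallest class which contains the cell attachments and is closed under finite and $\mathbb N$-indexed composition. An object is \emph{cellular} if the map to it from the initial object is a cofibration.
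\end{setting}

For $R\in\cA_{FA/}$, let $R_\bullet=(FV)^{\bullet+1}R$ be the bar resolution for the adjunction $\cC_{A/}\rightleftarrows\cA_{FA/}$. As a simplicial object of $\cA$, it does not depend on $A$.

\begin{lem}\label{lem:criterion}
The attachment $R\to R[A\to B]$ is admissible if and only if the map
\[\big|UV(R_\bullet[A\to B])\big|\longrightarrow UV(R[A\to B])\]
is an equivalence in $\cM$.
\end{lem}
\begin{proof}
We have $R_j=FY_j$ with $Y_j\in\cC_{A/}$, and so $R_j[A\to B]=F(Y_j\sqcup_AB)$. This attachment is admissible by (P1). The augmented simplicial object $VR_\bullet\to VR$ is split, so $|\bU R_\bullet|\simeq\bU R$. Therefore
\[\bU R\sqcup_{\bU FA}\bU FB\simeq|\bU R_\bullet\sqcup_{\bU FA}\bU FB|\simeq|\bU(R_\bullet[A\to B])|,\]
and the last realization is computed in $\cM$.
\end{proof}

\begin{prop}\label{prop:rectify}
In Setting \ref{set}, suppose that every cell attachment on a cellular object is admissible. Then $\bU\colon\cA\to\Alg_\bT(\cM)$ is a Dwyer--Kan localization.
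\end{prop}
\begin{proof}
We first show that $\bU$ restricts to a presentation on the full subcategory $\cA^c$ of cellular objects.

For (P1), the initial object is free on the initial object of $\cC$, so $\bU$ preserves it. Let $R\to R'$ be a map in $\cA^c$. The pushout along it of a cell attachment on $R$ is a cell attachment on $R'$. Both are admissible, so $\bU$ preserves this pushout by the pasting law. The same conclusions pass to finite and $\mathbb N$-indexed composites, since $\bU$ preserves filtered colimits.

For (P3), let $R_0$ be cellular and let $\bU R_0\to M$ be a map of $\bT$-algebras. Suppose that we have constructed a cellular $R_n$ with a map $\bU R_n\to M$. By (P3) for $\cC$, there is a cofibration $VR_n\to B_n$ with $UB_n\simeq M$ under $UVR_n$. Put
\[R_{n+1}=R_n[VR_n\to B_n],\]
attached along the counit. By admissibility, the maps from $\bU R_n$ and $UB_n$ extend to an algebra map $\bU R_{n+1}\to M$. Let $R_\infty=\colim R_n$. The sequence
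\[UVR_0\to UB_0\to UVR_1\to UB_1\to\cdots\]
lies over $M$, and each $UB_n\to M$ is an equivalence. Hence $\bU R_\infty\simeq M$.

For (P2), apply the same construction to a map $R_0\to S$ in $\cA$, now choosing $VR_n\to B_n\to VS$ by (P2) for $\cC$. The result is a functorial factorization into a cofibration and a weak equivalence.

By Lemma \ref{lem:approx}, the restriction of $\bU$ to $\cA^c$ is a Dwyer--Kan localization. The last construction did not require $S$ to be cellular. With $R_0$ initial, it gives a functor $\cA\to\cA^c$ with a natural weak equivalence to the identity. So $\cA^c$ and $\cA$ have the same localization.
\end{proof}

\subsection{Strict filtrations}

Equip $\Fil=\Fun((\mathbb N,\leq),\Cat_k)$ with Day convolution. The colimit functor $X\mapsto X_\infty$ and the associated graded functor $X\mapsto(\gr_nX)_n$ are symmetric monoidal and preserve colimits, since they are obtained by base change from the corresponding functors for pointed spaces. The same holds for the functor which sends a category to its constant filtration.

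\begin{defn}
An object $X\in\Fil$ is \emph{strict} if all the functors $X_n\to X_\infty$ are fully faithful. We then write $\Gamma_n$ for the colocalization of $\Ind(X_\infty)$ onto $\Ind(X_n)$. A map $f\colon X\to Y$ between strict objects is \emph{strict} if $f_\infty^R$ carries $\Ind(Y_n)$ into $\Ind(X_n)$ for all $n$.
\end{defn}

Equivalences of strict objects are strict, and so is every map from a constant object to a strict one.

\begin{prop}\label{prop:strict}
The strict objects and strict maps form a symmetric monoidal subcategory $\Fil^{\mathrm{str}}\subset\Fil$. It has all colimits, and the inclusion preserves them.
\end{prop}
\begin{proof}
Let $X$ be the colimit in $\Fil$ of a diagram $(X^\alpha)$ in $\Fil^{\mathrm{str}}$. The right adjoint of $\Ind(X_n)\to\Ind(X_\infty)$ is the limit of the right adjoints $\Ind(X^\alpha_\infty)\to\Ind(X^\alpha_n)$. Strictness says that the inclusions $\Ind(X_n^\alpha)\subseteq\Ind(X_\infty^\alpha)$ also commute with the transition functors. They therefore assemble into a fully faithful left adjoint. So $X$ is strict, and $\Ind(X_n)$ consists of the compatible families all of whose components lie in the $\Ind(X_n^\alpha)$. The right adjoint of $X^\alpha\to X$ extracts the component at $\alpha$. Hence these maps are strict, and a map from $X$ to a strict object is strict if and only if its restrictions to all the $X^\alpha$ are. This proves the claim about colimits.

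The argument for tensor products is a variant of \cite[Lem.\ 3.2.5]{HR}. Let $X,Y$ be strict and put $Z=X_\infty\otimes Y_\infty$. For $p=(i,j)$, the category $Z_p=X_i\otimes Y_j$ is a full subcategory of $Z$ with colocalization $\Gamma_p=\Gamma_i\otimes\Gamma_j$, and $\Gamma_p\Gamma_q\simeq\Gamma_{p\wedge q}$. We have $(X\otimes Y)_n=\colim_{p\in I}Z_p$, where $I=\{(i,j)\mid i+j\leq n\}$. An object of its Ind-completion is a diagram $(z_p)_{p\in I}$ in $\Ind(Z)$ with $z_q\simeq\Gamma_qz_p$ for $q\leq p$, and its image in $\Ind(Z)$ is $\colim_pz_p$. The map $I\to I_{\leq q}$ given by $p\mapsto p\wedge q$ is a right adjoint, hence cofinal. So
\[\Gamma_q\colim_{p\in I}z_p\simeq\colim_{p\in I}z_{p\wedge q}\simeq z_q.\]
Thus $(X\otimes Y)_n\to Z$ is fully faithful, and its image is generated by the $Z_p$ with $p\in I$. Finally, $(f\otimes g)^R\simeq f^R\otimes g^R$ preserves colimits, so this description shows that tensor products of strict maps are strict.
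\end{proof}

\begin{cor}\label{cor:filtrations}
Let $A\to B\to Q$ be a Karoubi sequence in $\Cat_k$.
\begin{enumerate}
\item The category $B^{\otimes n}$ has a finite $\Sigma_n$-equivariant strict filtration with quotients $\ind_{\Sigma_{n-i}\times\Sigma_i}^{\Sigma_n}(A^{\otimes n-i}\otimes Q^{\otimes i})$ for $0\leq i\leq n$.
\item Let $F$ be the free $\cO$-algebra functor. For $R\in\Alg_\cO(\Cat_k)_{FA/}$, the pushout $R\sqcup_{FA}FB$ has a strict filtration, natural in $R$, with $\bigoplus_n\gr_n\simeq R\sqcup FQ$.
\end{enumerate}
Moreover, colimits indexed by spaces preserve Karoubi sequences.
\end{cor}
\begin{proof}
Let $\widetilde B$ be the strict object $A\to B=B=\cdots$. Its associated graded is $A$ in degree $0$ and $Q$ in degree $1$. For (1), take $\widetilde B^{\otimes n}$.

For (2), take $P=R\sqcup_{FA}F\widetilde B$ in $\Alg_\cO(\Fil)$, with $R$ and $A$ constant. Then $P_\infty\simeq R\sqcup_{FA}FB$ and $\bigoplus_n\gr_nP\simeq R\sqcup_{FA}F(A\oplus Q)\simeq R\sqcup FQ$. By Proposition \ref{prop:strict} and \cite[Cor.\ 3.2.3.3]{HA}, the category $\Alg_\cO(\Fil^{\mathrm{str}})$ is cocomplete. Its functor to $\Alg_\cO(\Fil)$ preserves free algebras and sifted colimits, and hence all colimits. The span defining $P$ lies in $\Alg_\cO(\Fil^{\mathrm{str}})$, so $P$ is strict.

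For the last statement, a diagram of strict objects indexed by a space lies in $\Fil^{\mathrm{str}}$.
\end{proof}

\section{Motives of monoidal categories}\label{sec:operads}

\subsection{Tensor powers}

\begin{cons}
Let $G$ be a finite group. The category $\Fun(BG,\Cat_k)$ is compactly generated, and its Karoubi sequences form an accessible category. As in \cite[\S8]{BGT13}, localizing the spectral presheaves on its compact objects gives a universal finitary localizing invariant
\[U_G\colon\Fun(BG,\Cat_k)\longrightarrow\cM_G.\]
That is, for presentable stable $\mathcal E$, restriction along $U_G$ identifies $\Fun^L(\cM_G,\mathcal E)$ with the category of finitary localizing invariants. For the trivial group this is $\Mot_k$.

Induction and restriction preserve Karoubi sequences and filtered colimits, so they descend to an adjunction $\cM_H\rightleftarrows\cM_G$ of colimit-preserving functors. In the same way, the external tensor product descends to a functor $\boxtimes\colon\cM_G\times\cM_{G'}\to\cM_{G\times G'}$ which preserves colimits in each variable.
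\end{cons}

\begin{prop}\label{prop:powers}
The functor $A\mapsto U_{\Sigma_n}(A^{\otimes n})$ inverts motivic equivalences. The induced functor $P_n\colon\Mot_k\to\cM_{\Sigma_n}$ preserves sifted colimits.
\end{prop}
\begin{proof}
We induct on $n$, the cases $n\leq1$ being clear. Let $\Phi$ be the quotient functor of $\cM_{\Sigma_n}$ by the localizing subcategory generated by the objects induced from the subgroups $\Sigma_{n-i}\times\Sigma_i$ with $0<i<n$. An object whose restrictions to these subgroups vanish is right orthogonal to the kernel of $\Phi$. So $\Phi$ and these restrictions form a jointly conservative family of colimit-preserving functors, and it suffices to check both claims after applying each of them.

The restriction to $\Sigma_{n-i}\times\Sigma_i$ is $P_{n-i}(UA)\boxtimes P_i(UA)$, for which both claims hold by induction. On the other hand, $A\mapsto\Phi U_{\Sigma_n}(A^{\otimes n})$ preserves filtered colimits, and it is localizing by Corollary \ref{cor:filtrations}(1). It therefore factors through a colimit-preserving functor on $\Mot_k$.
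\end{proof}

\subsection{Algebras over an operad}

\begin{thm}\label{thm:operad}
The free--forgetful adjunction $\Cat_k\rightleftarrows\Alg_\cO(\Cat_k)$ satisfies \textup{(R1)} and \textup{(R2)}. The resulting functor $\bU\colon\Alg_\cO(\Cat_k)\to\Alg_{\bT_\cO}(\Mot_k)$ is a Dwyer--Kan localization.
\end{thm}
\begin{proof}
Condition (R1) is clear. By Corollary \ref{cor:filtrations}, the functor $A\mapsto(\cO(n)\otimes A)_{h\Sigma_n}$ on $\Fun(B\Sigma_n,\Cat_k)$ preserves Karoubi sequences. It also preserves filtered colimits, so it induces a colimit-preserving functor $\ell_n\colon\cM_{\Sigma_n}\to\Mot_k$. The free algebra on $A$ is $\bigoplus_n(\cO(n)\otimes A^{\otimes n})_{h\Sigma_n}$. So Proposition \ref{prop:powers} gives (R2), with
\begin{equation}\label{eq:monad}
\bT_\cO(M)\simeq\bigoplus_{n\geq0}\ell_nP_n(M).
\end{equation}

Call an algebra $R$ \emph{flat} if the attachment $R\to R[0\to Z]=R\sqcup FZ$ is admissible for every $Z$. The initial algebra is flat, and flat algebras are closed under filtered colimits. We claim that every cell attachment $R\to R[A\to B]$ on a flat algebra is admissible and has flat target. It follows that all cellular algebras are flat, and Proposition \ref{prop:rectify} finishes the proof.

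Put $Q=B/A$. By Corollary \ref{cor:filtrations}(2), the map
\[|U(R_\bullet[A\to B])|\longrightarrow U(R[A\to B])\]
is the colimit of a map of $\mathbb N$-filtered motives. Since the filtrations are strict, the sum of its graded pieces is $|U(R_\bullet\sqcup FQ)|\to U(R\sqcup FQ)$. This is an equivalence by flatness and Lemma \ref{lem:criterion}. So the displayed map is an equivalence, and the attachment is admissible by the same lemma.

Now apply this conclusion to $A\to B\oplus Z$. We get
\[\bU(R[A\to B]\sqcup FZ)\simeq(\bU R\sqcup_{\bU FA}\bU FB)\sqcup\bU FZ\simeq\bU(R[A\to B])\sqcup\bU FZ,\]
so $R[A\to B]$ is flat.
\end{proof}

\subsection{The monad on spectra}

The functor $K\colon\Alg_{\bT_\cO}(\Mot_k)\to\Sp$ has a left adjoint, which sends $X$ to the free algebra on $X\otimes\one$. We define $\TT_\cO$ to be the resulting monad, so that $\TT_\cO(X)=K(\bT_\cO(X\otimes\one))$.

\begin{thm}\label{thm:spectra}
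The functor $K\colon\Alg_\cO(\Cat_k)\to\Alg_{\TT_\cO}(\Sp)$ is a Dwyer--Kan localization. There are genuine $\Sigma_n$-spectra $\bK_{\cO,n}$ with $\bK_{\cO,n}^H\simeq K(\cO(n)_{hH}\otimes\Perf(k))$ and a natural equivalence
\[\TT_\cO(X)\simeq\bigoplus_{n\geq0}(\bK_{\cO,n}\otimes\mathrm N^nX)^{\Sigma_n}.\]
\end{thm}

In particular, the usual functor $K\colon\Alg_\cO(\Cat_k)\to\Alg_\cO(\Sp)$ factors uniquely through $\Alg_{\TT_\cO}(\Sp)$. This defines the underlying $\cO$-ring of a $\TT_\cO$-algebra.

For the formula we use the genuine $G$-motives $\Mot_G^{\mathrm{loc}}$ of Hilman--Ramzi. By \cite[Thm.\ B]{HR}, they form a $G$-stable, $G$-presentable, $G$-symmetric monoidal category, and the functor to $G$-spectra corepresented by the unit is lax $G$-symmetric monoidal. Let $\iota_G\colon\Sp_G\to\Mot_G^{\mathrm{loc}}$ be its left adjoint. For each map $w$ of finite $G$-sets, the lax structure has a mate $\nu_w\colon\iota w_\otimes\to w_\otimes\iota$. These mates are compatible with composition and base change.

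\begin{lem}\label{lem:norms}
All the maps $\nu_w$ are equivalences.
\end{lem}
\begin{proof}
If $w$ has empty source, this says that $\iota(\Sph)\simeq\one$. The map $\iota(Y\otimes Z)\to\iota Y\otimes\iota Z$ is a transformation between functors which preserve $G$-colimits in $Z$, and it is an equivalence for $Z=\Sph$. This settles fold maps.

By induction on $|G|$, it remains to treat $\nu\colon\iota_G\mathrm N_H^GY\to\mathrm N_H^G\iota_HY$ for a proper subgroup $H$. By base change and induction, it is an equivalence after restriction to every proper subgroup. By \cite[Obs.\ 2.2.7]{HR}, it suffices to check it after applying the localization $\Phi^{\mathcal P}$ away from the properly induced objects.

Both sides then preserve colimits in $Y$. For the source, $\Phi^{\mathcal P}\iota_G$ factors through geometric fixed points, and $\Phi^G\mathrm N_H^G\simeq\Phi^H$. For the target, this is \cite[Cor.\ 3.2.4]{HR}. Let $Y=\Sigma^\infty_+H/L$. If $L\neq H$, both sides vanish, because the norms are sums indexed by the $G$-set $\Map_H(G,H/L)$, which has no fixed point. If $L=H$, the map is an equivalence by unitality.
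\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectra}]
The functor $K\colon\Alg_{\bT_\cO}(\Mot_k)\to\Sp$ preserves sifted colimits. So the first statement follows from Theorem \ref{thm:operad} and Recollections \ref{rec:monads}(1).

Let $G=\Sigma_n$. Taking the underlying category with $G$-action and tensoring with $\Perf(k)$ induces a colimit-preserving functor $b\colon\Mot_G^{\mathrm{loc}}\to\cM_G$. The underlying category of a norm is the corresponding tensor power, as in the proof of \cite[Prop.\ 4.1.4]{HR}. So Lemma \ref{lem:norms} gives a natural equivalence $P_n(X\otimes\one)\simeq b\iota_G(\mathrm N^nX)$.

The functor $K\ell_nb\iota_G\colon\Sp_G\to\Sp$ preserves colimits. Since $\Sp_G$ is rigid, this functor is $(\bK_{\cO,n}\otimes-)^G$ for a unique $G$-spectrum $\bK_{\cO,n}$. Evaluating at the self-dual object $\Sigma^\infty_+G/H$ computes the $H$-fixed points. The formula now follows from \eqref{eq:monad}.
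\end{proof}

\section{Rigid tensor categories}\label{sec:rigid}

We write $\Sym(A)=\bigoplus_n\Sym^n(A)$ for the free tensor category on $A$, where $\Sym^n(A)=(A^{\otimes n})_{h\Sigma_n}$, and we put $\bSym=\bT_{\EE_\infty}$. The opposite of a $k$-linear category is $k$-linear through the duality of $\Perf(k)$. This gives an autoequivalence $M\mapsto M\op$ of $\Mot_k$ which fixes the unit.

\subsection{Definitions and constructions}

\begin{recollect}[Free rigid categories]\label{rec:free}
Let $\Fr(A)$ be the free rigid tensor category on $A\in\Cat_k$, and put $E(A)=\End(\one_{\Fr(A)})$. By its universal property, $\Fr(A)$ is generated as a thick subcategory by tensor products of objects of $A$ and their duals. Ramzi \cite{Free} describes its Ind-completion as an oplax colimit over the one-dimensional cobordism category. We use two consequences, see \cite[\S4]{Free}.
\begin{enumerate}[label=(F\arabic*)]
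\item The ring $E(A)$ is the free commutative $k$-algebra on $\HH(A)_{hS^1}$, where $\HH$ is Hochschild homology over $k$. The class of an endomorphism in $\HH(A)$ corresponds to its trace. Like the oplax colimit, this equivalence is natural in $A$, for the functoriality of traces from \cite[\S2]{HSS}.
\item For $a_1,\dots,a_p,b_1,\dots,b_q\in A$, tensoring and permuting morphisms gives an equivalence
\[\bigoplus_\sigma E(A)\otimes_k\bigotimes_i\hom_A(a_i,b_{\sigma(i)})\longrightarrow\hom_{\Fr(A)}\Big(\bigotimes_ia_i,\bigotimes_jb_j\Big),\]
where $\sigma$ runs over the bijections $\{1,\dots,p\}\to\{1,\dots,q\}$.
\end{enumerate}
A direct proof of (F2) is given in Appendix \ref{app}.
\end{recollect}

\begin{cons}
The finitary localizing invariant $\HH(-)_{hS^1}$ induces a left adjoint functor $\Mot_k\to\Mod_k$. Let $D\in\Mot_k$ be the value of its right adjoint at $k$. Then $K(D)\simeq\hom_k(k_{hS^1},k)\simeq k^{BS^1}$. Define
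\[\Cat_k^{\mathrm{tr}}=\Cat_k\times_{\Mot_k}(\Mot_k)_{/D}.\]
Its objects are categories $A$ with a \emph{trace} $\HH(A)_{hS^1}\to k$. By (F1), a trace is the same as a $k$-algebra map $E(A)\to k$.

With the fully faithful functors as cofibrations, $U\colon\Cat_k^{\mathrm{tr}}\to(\Mot_k)_{/D}$ is a finitary presentation. Indeed, every colimit in $\Cat_k$ which is preserved by $U$ lifts to $\Cat_k^{\mathrm{tr}}$. In (P2) and (P3), the intermediate category inherits its map to $D$ from the target.

For $A\in\Cat_k^{\mathrm{tr}}$, put
\[F(A)=\Fr(A)\otimes_{\Perf(E(A))}\Perf(k)\in\Rig_k.\]
For $R\in\Rig_k$, let $V(R)$ be $R$ with the trace $E(R)\to\End(\one_R)\simeq k$ induced by the counit $\Fr(R)\to R$. A map $F(A)\to R$ is a map $\Fr(A)\to R$ together with an identification of the induced map $E(A)\to k$ with the given trace. Hence $F$ is left adjoint to $V$.

The trace of $V(R)$ induces the \emph{dimension map} $K(R)\to K(D)\simeq k^{BS^1}$. Its composite to $k$ sends the class of an object to the dimension of that object.
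\end{cons}

\subsection{Traceless tensors}

\begin{thm}\label{thm:rigidmonadic}
The adjunction $F\colon\Cat_k^{\mathrm{tr}}\rightleftarrows\Rig_k\colon V$ satisfies \textup{(R1)} and \textup{(R2)}. For the induced monad $\bT_{\mathrm{rig}}$, the functor $\Rig_k\to\Alg_{\bT_{\mathrm{rig}}}((\Mot_k)_{/D})$ is a Dwyer--Kan localization.
\end{thm}

The functor $B\oplus B\op\to F(B)$ given by $(b,b')\mapsto b\oplus b'^\vee$ extends to a tensor functor $\Sym(B\oplus B\op)\to F(B)$. This is far from fully faithful, because of the evaluation and coevaluation maps. But these maps factor through shorter tensor products, so they should vanish in the associated graded of the filtration by length. The following proposition makes this precise, relative to a subcategory of $B$.

\begin{prop}\label{prop:traceless}
Let $A\to B$ be a cofibration in $\Cat_k^{\mathrm{tr}}$, and let $Q=B/A\in\Cat_k$. Let $F_n\subseteq F(B)$ be the thick $F(A)$-submodule generated by the tensor products of at most $n$ objects of $B\oplus B\op$, and put $F_{-1}=0$. Then multiplication $F(A)\otimes\Sym^n(B\oplus B\op)\to F_n$ induces an equivalence of $F(A)$-modules
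\[F(A)\otimes\Sym^n(Q\oplus Q\op)\simeq F_n/F_{n-1}.\]
\end{prop}

Taking $A=0$, for which $F(A)=\Perf(k)$, we obtain the following.

\begin{cor}\label{cor:freerigid}
For every $B\in\Cat_k^{\mathrm{tr}}$, the natural functor $\Sym(B\oplus B\op)\to F(B)$ is a motivic equivalence.\qed
\end{cor}

\begin{proof}[Proof of Proposition \ref{prop:traceless}]
Put $C=B\oplus B\op$, $C_0=A\oplus A\op$ and $\cW=\Ind(F(B))$. We suppress the colimit-preserving functor $\Ind(C)\to\cW$ from the notation. We call the objects of $C$ \emph{letters} and their tensor products \emph{words}. The dual of a letter is a letter, and $C_0$ is closed under duals. By (F2), $\hom_\cW(c',c)\simeq\hom_C(c',c)$ for letters $c,c'$.

For $c,c'\in\Ind(C)$, let $\langle c,c'\rangle=\hom_\cW(\one,c\otimes c')$. For $c_1,\dots,c_m\in\Ind(C)$, multiplication gives an equivalence
\begin{equation}\label{eq:wick}
\bigoplus_\pi\bigotimes_{\{s,t\}\in\pi}\langle c_s,c_t\rangle\xrightarrow{\ \simeq\ }\hom_\cW(\one,c_1\otimes\cdots\otimes c_m),
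\end{equation}
where $\pi$ runs over the perfect matchings of $\{1,\dots,m\}$. Indeed, both sides preserve colimits in each variable, so we may take each $c_s$ in $B$ or in $B\op$. The map is then (F2) after base change along $E(B)\to k$.

\smallskip
\textbf{The comparison functor.}
For a letter $c$, let $c\to\bar c$ be the map in $\Ind(C)$ with fiber in $\Ind(C_0)$ and with $\bar c$ right orthogonal to $C_0$. Thus $\hom(c',\bar c)\simeq\hom_{C/C_0}(c',c)$ for letters $c'$, and $\langle a,\bar c\rangle=0$ for $a\in C_0$.

Let $\mathcal X=F(A)\otimes\Sym^n(C)$. It is generated by the objects $y=r\otimes(c_1\cdots c_n)$, where $r$ is a word in $C_0$ and the $c_s$ are letters. Let $\mathcal X_0$ be the thick subcategory generated by those $y$ for which some $c_s$ lies in $C_0$. Put $\bar y=r\otimes(\bar c_1\cdots\bar c_n)\in\Ind(\mathcal X)$. The fiber of $y\to\bar y$ lies in $\Ind(\mathcal X_0)$. For another generator $x=r'\otimes(c_1'\cdots c_n')$ we have
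\begin{equation}\label{eq:sourcehom}
\hom(x,\bar y)\simeq\hom_{F(A)}(r',r)\otimes_k\bigoplus_{\sigma\in\Sigma_n}\bigotimes_s\hom_{C/C_0}(c'_{\sigma(s)},c_s).
\end{equation}
So $\bar y$ is right orthogonal to $\mathcal X_0$, and $\mathcal X/\mathcal X_0\simeq F(A)\otimes\Sym^n(C/C_0)$.

The multiplication $\mu\colon\mathcal X\to F_n$ sends $\mathcal X_0$ into $F_{n-1}$. It therefore induces an $F(A)$-linear functor $\bar\mu\colon\mathcal X/\mathcal X_0\to F_n/F_{n-1}$ whose image generates. It remains to show that $\bar\mu$ is fully faithful.

\smallskip
\textbf{The traceless part of a word.}
Fix $y$ as above, and put $w=c_1\otimes\cdots\otimes c_n$ and $\bar w=\bar c_1\otimes\cdots\otimes\bar c_n$ in $\cW$. We work with $\mathbb N^n$-graded objects, and identify a subset $S\subseteq[n]=\{1,\dots,n\}$ with its indicator function in $\mathbb N^n$.

Let $Z$ be the free graded commutative algebra in $\cW$ on the objects $\bar c_s$, placed in degrees $\{s\}$. Let $P$ be the free graded commutative $k$-algebra on the modules $\langle\bar c_s,\bar c_t\rangle$ for $s<t$, placed in degrees $\{s,t\}$. Then
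\[Z_S\simeq\bigotimes_{s\in S}\bar c_s,\qquad P_S\simeq\bigoplus_\pi\bigotimes_{\{s,t\}\in\pi}\langle\bar c_s,\bar c_t\rangle,\]
where $\pi$ runs over the perfect matchings of $S$. The evaluation maps $\langle\bar c_s,\bar c_t\rangle\otimes_k\one\to\bar c_s\otimes\bar c_t$ make $Z$ a $P$-algebra. Define
\[w^\natural=(Z\otimes_Pk)_{[n]}\in\cW.\]

There are maps $w\to\bar w=Z_{[n]}\to w^\natural$. The fiber of the first is a finite extension of tensor products of $n$ objects of $\Ind(C)$, one of which lies in $\Ind(C_0)$. By the normalized bar construction, the cofiber of the second is built from tensor products of $k$-modules with the objects $Z_S$ for $S\subsetneq[n]$. Hence the fiber of $r\otimes w\to r\otimes w^\natural$ lies in $\Ind(F_{n-1})$.

\smallskip
\textbf{Maps into the traceless part.}
Let $u$ be any word, and consider the graded $P$-module $M=\hom_\cW(u,r\otimes Z)$. The functor $\hom_\cW(u,r\otimes-)$ is $k$-linear and preserves colimits, so
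\[\hom_\cW(u,r\otimes w^\natural)\simeq(M\otimes_Pk)_{[n]}.\]
By \eqref{eq:wick}, $M_S$ is a sum over the perfect matchings of the set formed by the letters of $u^\vee$, the letters of $r$ and the elements of $S$. Let $M^0_S$ be the sum over those matchings which have no pair inside $S$. A general matching consists of a perfect matching of a subset $S'\subseteq S$ and a matching which contributes to $M^0_{S\setminus S'}$. So the map of $P$-modules $P\otimes_kM^0\to M$ is an equivalence in all degrees $S\subseteq[n]$. It follows that the composite
\begin{equation}\label{eq:composite}
M^0_{[n]}\longrightarrow\hom_\cW(u,r\otimes\bar w)\longrightarrow\hom_\cW(u,r\otimes w^\natural)
\end{equation}
is an equivalence.

Since $\langle a,\bar c_s\rangle=0$ for $a\in C_0$, a summand of $M^0_{[n]}$ vanishes unless every $\bar c_s$ is paired with a letter of $u^\vee$ that does not lie in $C_0$. In particular $M^0_{[n]}=0$ when $u$ has fewer than $n$ letters outside $C_0$. So $r\otimes w^\natural$ is right orthogonal to $F_{n-1}$.

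\smallskip
\textbf{Conclusion.}
By Recollections \ref{rec:linear}(3), the map induced by $\bar\mu$ on morphisms from $x$ to $y$ is therefore
\[\hom(x,\bar y)\longrightarrow\hom_\cW(\mu x,r\otimes\bar w)\longrightarrow\hom_\cW(\mu x,r\otimes w^\natural).\]
Take $u=\mu x$. The matchings which contribute to $M^0_{[n]}$ pair the $\bar c_s$ bijectively with the duals of the $c'_t$, and match the letters of $r'^\vee\otimes r$ among themselves. By \eqref{eq:sourcehom} and the formula \eqref{eq:wick} for $F(A)$, the first map above is an equivalence onto the summand $M^0_{[n]}$. So the composite is the equivalence \eqref{eq:composite}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidmonadic}]
Let $A\to B$ be a cofibration with quotient $Q$, and let $F(A)\to R$ be a map in $\Rig_k$. The pushout $R'=R\otimes_{F(A)}F(B)$ in $\CAlg(\Cat_k)$ is generated by dualizable objects, so it is rigid. By Proposition \ref{prop:traceless} and Recollections \ref{rec:linear}(4), it has a strict filtration, natural in $R$, with quotients
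\[R\otimes\Sym^n(Q\oplus Q\op).\]
The case $n=0$ shows that $R\to R'$ is fully faithful, so $R'\in\Rig_k$. The category $\Rig_k$ is also closed under filtered colimits, which are computed in $\Cat_k$. This proves (R1).

By Corollary \ref{cor:freerigid} and Theorem \ref{thm:operad}, the monad $VF$ preserves weak equivalences, and the underlying motive of $\bT_{\mathrm{rig}}(M)$ is naturally $\bSym(M\oplus M\op)$. Colimits in $(\Mot_k)_{/D}$ are computed in $\Mot_k$, so (R2) holds.

Finally, the map in Lemma \ref{lem:criterion} is filtered, and its graded pieces are obtained by tensoring the equivalence $|UR_\bullet|\to UR$ with the motives $U\Sym^n(Q\oplus Q\op)$. So every cell attachment is admissible, and Proposition \ref{prop:rectify} applies.
\end{proof}

\subsection{Involutions and dimensions}

Taking opposites defines a $C_2$-action on symmetric monoidal categories. By \cite[Thm.\ 7.7]{HLS}, dualization makes every rigid one a homotopy fixed point, functorially. Applied to $\Perf(k)$, this gives a $C_2$-action on $\CAlg(\Cat_k)$. Applied to rigid categories under $\Perf(k)$, it gives a functor
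\begin{equation}\label{eq:dual}
\Rig_k\longrightarrow\CAlg(\Cat_k)^{hC_2}.
\end{equation}
The action preserves motivic equivalences and K-theory equivalences. By Theorems \ref{thm:operad} and \ref{thm:spectra}, it descends to $\Lambda_k^{\mathrm{mot}}:=\Alg_\bSym(\Mot_k)$ and to $\Lambda_k$.

\begin{thm}\label{thm:rigid}
The motive $D$ and the spectrum $k^{BS^1}$ lift canonically to $(\Lambda_k^{\mathrm{mot}})^{hC_2}$ and $\Lambda_k^{hC_2}$ respectively. The functor \eqref{eq:dual} induces Dwyer--Kan localizations
\[\Rig_k\longrightarrow\big((\Lambda_k^{\mathrm{mot}})^{hC_2}\big)_{/D}\qquad\text{and}\qquad\Rig_k\longrightarrow\big(\Lambda_k^{hC_2}\big)_{/k^{BS^1}}.\]
\end{thm}
\begin{proof}
Let $\mathcal R$ be the localization of $\Rig_k$ at the motivic equivalences. By Theorem \ref{thm:rigidmonadic}, it is monadic over $(\Mot_k)_{/D}$. In particular it has a terminal object, with underlying motive $D$. The functor \eqref{eq:dual} induces a functor $\mathcal R\to(\Lambda_k^{\mathrm{mot}})^{hC_2}$, and the image of the terminal object is the required lift of $D$. We obtain a functor
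\[\Psi\colon\mathcal R\longrightarrow\big((\Lambda_k^{\mathrm{mot}})^{hC_2}\big)_{/D}\]
over $(\Mot_k)_{/D}$.

The forgetful functor $(\Lambda_k^{\mathrm{mot}})^{hC_2}\to\Lambda_k^{\mathrm{mot}}$ is conservative and preserves colimits. Its left adjoint has underlying functor $Y\mapsto Y\sqcup Y\op$. Hence the target of $\Psi$ is also monadic over $(\Mot_k)_{/D}$, and its free object on $M$ is
\[\bSym(M)\sqcup\bSym(M)\op\simeq\bSym(M\oplus M\op).\]
Write $M=UA$ with $A\in\Cat_k^{\mathrm{tr}}$. The comparison map between free objects is induced by $A\to F(A)$ on the first summand, and by its conjugate under dualization on the second. It is thus the motive of $\Sym(A\oplus A\op)\to F(A)$, which is an equivalence by Corollary \ref{cor:freerigid}. So $\Psi$ is an equivalence by Recollections \ref{rec:monads}(2).

For the second functor, apply Recollections \ref{rec:monads}(1) to the composite adjunction $\Sp_{/k^{BS^1}}\rightleftarrows(\Mot_k)_{/D}\rightleftarrows\mathcal R$. It shows that the localization of $\Rig_k$ at the K-theory equivalences is monadic over $\Sp_{/k^{BS^1}}$. Its terminal object provides the lift of $k^{BS^1}$, and we again have to compare free objects. For $M=X\otimes\one$ we have $M\op\simeq X\otimes\one$. The functor $\Lambda_k^{\mathrm{mot}}\to\Lambda_k$ sends the free algebra on $X\otimes\one$ to the free algebra on $X$, naturally in $X$, so it preserves the coproduct $\bSym(M)\sqcup\bSym(M)\op$. The comparison map is therefore the K-theory of the previous one, and is an equivalence.
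\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Operations on K-groups}

\begin{cor}\label{cor:operations}
Let $a,b\in\mathbb Z$. The space of natural transformations $\Omega^{\infty+a}K\to\Omega^{\infty+b}K$ of functors on $\CAlg(\Cat_k)$ is
\[\Omega^{\infty+b}\bigoplus_{n\geq0}(\bK_{\EE_\infty,n}\otimes S^{a\rho_n})^{\Sigma_n}.\]
Its set of components is the set of natural transformations $K_a\to K_b$ of set-valued functors.
\end{cor}
\begin{proof}
By Theorem \ref{thm:spectra}, we may compute both kinds of transformations on $\Lambda_k$. There $\Omega^{\infty+a}$ is corepresented by the free algebra on $S^a$, and $\pi_a$ is corepresented by the same object in the homotopy category. Now use the Yoneda lemma and the equivalence $\mathrm N^nS^a\simeq S^{a\rho_n}$.
\end{proof}

\subsection{Homotopy K-theory of \texorpdfstring{$\EE_3$}{E3}-monoidal categories}

\begin{thm}\label{thm:E3}
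Let $k$ be a discrete commutative ring. Theorem \ref{thm:spectra} holds with $KH$ in place of $K$. For $m\geq3$, the forgetful functor $\CAlg(\Cat_k)\to\Alg_{\EE_m}(\Cat_k)$ induces an equivalence between the localizations at the $KH$-equivalences.
\end{thm}
\begin{proof}
Replace each $\cM_G$ by its stable Bousfield localization at the maps $U_G(A)\to U_G(A[t])$, where $A[t]=A\otimes\Perf(k[t])$. For trivial $G$, the unit of this category is compact and corepresents $KH$ \cite{Tab}. The functor to it from $\Cat_k$ is a composite of localizations, so it is a finitary presentation by Lemma \ref{lem:approx}. Induction, restriction, $\boxtimes$ and $\ell_n$ commute with $A\mapsto A[t]$, so they descend.

The proof of Proposition \ref{prop:powers} now needs one more observation. The map $A^{\otimes n}\to A[t]^{\otimes n}=A^{\otimes n}[t_1,\dots,t_n]$ becomes an equivalence, because of the $\Sigma_n$-equivariant homotopy $t_i\mapsto st_i$. With this, the proofs of Theorems \ref{thm:operad} and \ref{thm:spectra} apply unchanged.

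Both localizations in the statement are therefore monadic over spectra. By Recollections \ref{rec:monads}(2) and the formula for the monads, it suffices to show that
\[KH(\EE_m(n)_{hH}\otimes\Perf(k))\longrightarrow KH(BH\otimes\Perf(k))\]
is an equivalence for all $H\leq\Sigma_n$. This map is induced by the map of connective rings $k[\Omega(\EE_m(n)_{hH})]\to k[H]$. That map is an isomorphism on $\pi_0$, since the configuration space $\EE_m(n)$ is simply connected for $m\geq3$. The functor $KH$ inverts such maps by \cite[Prop.\ 3.14]{LT}.
\end{proof}

\subsection{Every animated \texorpdfstring{$\lambda$}{lambda}-ring is a K-theory spectrum}

An \emph{animated $\lambda$-ring} is a finite-product-preserving presheaf of spaces on the category of finitely generated free $\lambda$-rings. We regard a field of characteristic zero as a $\lambda$-ring by $\lambda^n(x)=\binom xn$.

\begin{thm}\label{thm:lambda}
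Let $k$ be a field of characteristic zero, and let $L$ be an animated $\lambda$-ring.
\begin{enumerate}
\item There are a $k$-linear tensor category $R$ and an equivalence of commutative ring spectra $K(R)\simeq L$ which respects the $\lambda$-operations on $\pi_0$.
\item Suppose that $L$ has a $C_2$-action, possibly trivial, and an invariant $\lambda$-homomorphism $d\colon\pi_0L\to k$. Then we can take $R\in\Rig_k$, in such a way that dualization induces the action and $d$ is the dimension.
\end{enumerate}
\end{thm}
\begin{proof}
Exterior powers make $K_0$ of a $k$-linear tensor category a $\lambda$-ring (see \cite{Hei,BGMN}). So $\pi_0$ is a functor from $\Lambda_k$ to $\lambda$-rings. For a finite set $S$, the category $\Sym(\Perf(k)^{\oplus S})$ is a sum of copies of $\Perf(k)$, indexed by the $S$-tuples of partitions. Thus $\TT_{\EE_\infty}(\Sigma_+^\infty S)$ is connective. Its $\pi_0$ is the $S$-fold tensor power of the ring of symmetric functions, which is the free $\lambda$-ring on $S$.

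Since $\TT_{\EE_\infty}$ preserves sifted colimits, it preserves connective spectra. So the connective algebras form a coreflective subcategory $\Lambda_k^{\mathrm{cn}}\subseteq\Lambda_k$, with coreflection given by the connective cover. On this subcategory, $\Omega^\infty$ is conservative and preserves sifted colimits. Hence $\Lambda_k^{\mathrm{cn}}$ is the category of finite-product-preserving presheaves on the full subcategory $\mathbb L$ of free algebras on finite sets \cite[Cor.\ 4.7.3.18]{HA}.

By the computation above, $\pi_0$ identifies the homotopy category of $\mathbb L$ with the category of finitely generated free $\lambda$-rings. In particular the discrete objects of $\Lambda_k$ are the $\lambda$-rings. Restriction along $\pi_0$ defines a functor $H$ from animated $\lambda$-rings to $\Lambda_k^{\mathrm{cn}}$. It is compatible with underlying commutative ring spectra, since this holds for free $\lambda$-rings, which are discrete, and everything preserves sifted colimits. Now (1) follows by applying Theorem \ref{thm:spectra} to $H(L)$.

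For (2), the $C_2$-action on $\Lambda_k$ preserves $\mathbb L$ and $\Lambda_k^{\mathrm{cn}}$. The identity on objects gives a natural isomorphism of $\lambda$-rings $K_0(R\op)\cong K_0(R)$ whose square is the identity. So $\pi_0$, and hence $H$, is $C_2$-equivariant for the trivial action on animated $\lambda$-rings. Thus $H(L)$ is an object of $\Lambda_k^{hC_2}$.

The connective cover of $k^{BS^1}$ is the discrete group $k$. Its structure as a $\lambda$-ring with involution is that of $K_0(R)$, for a rigid $R$ whose dimension map is an equivalence. Dimensions are multiplicative and invariant under duality, and $\dim(\bigwedge^nx)=\binom{\dim x}{n}$. So this is the binomial structure with the trivial involution. Hence $d$ defines a map $H(L)\to H(k)\to k^{BS^1}$ in $\Lambda_k^{hC_2}$, and Theorem \ref{thm:rigid} provides the required category.
\end{proof}

\appendix

\section{Mapping spectra in free rigid categories}\label{app}

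We deduce (F2) of Recollections \ref{rec:free} from the one-dimensional cobordism hypothesis \cite{Har}.

\begin{proof}[Proof of \textup{(F2)}]
Let $S$ be a set of representatives for the objects of $A$, and let $\Cat(S)$ be the category of $\Mod_k$-enriched categories with object set $S$. It is monadic over the category $\Mod_k^{S\times S}$ of quivers, and its sifted colimits are computed on mapping objects. We prove (F2) for every $\mathfrak a\in\Cat(S)$ and for objects $a_i,b_j\in S$. Here $\Fr(\mathfrak a)$ denotes the free rigid category on the perfect $\mathfrak a$-modules.

If $\mathfrak a$ is initial, the cobordism hypothesis identifies $\mathcal V:=\Ind\Fr(\mathfrak a)$ with the $\Mod_k$-valued presheaves on the category of oriented one-dimensional cobordisms whose components are labelled by $S$. Let $O\colon\Cat(S)\to\CAlg(\mathcal V)$ be the left adjoint of the functor
\[\Theta\longmapsto\big(\hom_{\mathcal V}(x,\Theta\otimes y)\big)_{x,y\in S}.\]
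For general $\mathfrak a$ we have $\Ind\Fr(\mathfrak a)\simeq\Mod_{O(\mathfrak a)}(\mathcal V)$. Indeed, let $f$ be a symmetric monoidal left adjoint out of $\mathcal V$. Its extensions to either side are classified by the maps in $\Cat(S)$ from $\mathfrak a$ to the category with mapping objects $\hom(fx,fy)\simeq\hom_{\mathcal V}(x,f^R\one\otimes y)$.

It follows that $\hom_{\Fr(\mathfrak a)}(u,v)\simeq\hom_{\mathcal V}(u,O(\mathfrak a)\otimes v)$ for tensor products $u,v$ of elements of $S$. So both sides of (F2) preserve sifted colimits in $\mathfrak a$, and we may assume that $\mathfrak a$ is free on a quiver $(V_{xy})$. Then $O(\mathfrak a)$ is the free commutative algebra on $\bigoplus_{x,y}V_{xy}\otimes x\otimes y^\vee$.

Expand this algebra, and glue the two boundary points of each factor $x\otimes y^\vee$ to a marked point. This identifies $\hom_{\mathcal V}(u,O(\mathfrak a)\otimes v)$ with a colimit over the space of cobordisms from $u$ to $v$ with finitely many marked points, whose complement has its components labelled by $S$. The value at such a cobordism is the tensor product of the modules $V_{xy}$ over its marked points.

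A cobordism is the disjoint union of its closed part and its arcs, and the arcs determine a bijection $\sigma$. The space of marked arcs with given endpoints is homotopy discrete. So the arc from $a_i$ to $b_{\sigma(i)}$ contributes the sum over all paths in the quiver, which is $\hom_{\mathfrak a}(a_i,b_{\sigma(i)})$. The closed part contributes $E(\mathfrak a)$, by the case $u=v=\one$. The map in (F2) is induced by disjoint union, so it is an equivalence.
\end{proof}

\end{document}
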